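\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{keylemma}{Key Lemma}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\F}{\mathbb F}

\begin{document}

\title{A proof of Eggert's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16N40, 13E10, 13A35, 16T25, 16U60, 20M14}

\begin{abstract}
Eggert conjectured in 1971 that a finite-dimensional commutative nilpotent algebra $R$ of characteristic $p$ satisfies $\dim R\ge p\dim R^{(p)}$, where $R^{(p)}$ is spanned by the $p$-th powers. We prove this for every prime $p$ and every field of characteristic $p$. We also prove a sharp generalization to $n$-th powers in characteristic zero or at least $n$, which answers a question of Bergman in those characteristics. As consequences we determine the abelian multiplicative groups of finite braces with elementary abelian additive group, the isomorphism types of abelian regular subgroups of $\mathrm{AGL}_d(\F_p)$, and the finite abelian unit groups of rings of prime characteristic. We also obtain Bergman's conjecture on powers in finite commutative nilpotent semigroups.
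\end{abstract}

\maketitle

\section{Introduction}

Algebras are associative and need not have an identity. Throughout, $R$ is a finite-dimensional commutative nilpotent algebra over a field $k$, and
\[
S=\{s\in R: sR=0\}
\]
is its annihilator. If $\operatorname{char}k=p>0$, let $R^{(p)}$ be the subalgebra spanned by the elements $x^p$, $x\in R$. When $k$ is perfect, this is the set of $p$-th powers.

The operation $a\circ b=a+b+ab$ makes $R$ into an abelian group $R^\circ\cong1+R$, the \emph{adjoint group}. In order to decide which finite groups arise in this way, Eggert \cite{Eg} conjectured that
\begin{equation}\label{eq:eggert}
\dim R\ \ge\ p\,\dim R^{(p)} .
\end{equation}

The conjecture also arises in the study of factorized $p$-groups \cite{AK2}, and it can be read as a statement about braces, the structures introduced by Rump \cite{Ru} to study set-theoretic solutions of the Yang--Baxter equation. In that setting Smoktunowicz \cite[Questions 3 and 4]{Sm} recorded two questions on nil rings as being related to Eggert's conjecture. Gubarev \cite{Gu} recently answered both negatively. His examples are infinite-dimensional and noncommutative, and do not decide \eqref{eq:eggert}.

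\subsection*{Previous results}
Inequality \eqref{eq:eggert} was known in the following cases:
\begin{itemize}
\item $\dim R^{(p)}\le4$, by Amberg and Kazarin \cite{AK1}, following work on smaller dimensions by Eggert \cite{Eg}, Stack \cite{St1,St2} and others;
\item $R^{(p)}$ is generated by at most two elements, by Korbel\'a\v r \cite{Ko1,Ko2};
\item several special classes, among them graded algebras subject to further restrictions, by McLean \cite{Mc1,Mc2}, Kim and Park \cite{KP}, and Bergman \cite{Be}.
\end{itemize}
A general proof published in 2002 \cite{Ha} turned out to be flawed. Bergman \cite{Be} surveys the problem and proposes several generalizations. To our knowledge the conjecture was open for every prime, even for graded algebras generated in degree one.

\subsection*{New results}
We prove the conjecture in a slightly stronger form.

\begin{mainthm}\label{thm:A}
Let $R$ be a finite-dimensional commutative nilpotent algebra over any field of characteristic $p>0$. Then
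\[
\dim R\ \ge\ p\,\dim R^{(p)}+\dim S/(S\cap R^{(p)}).
\]
In particular, Eggert's conjecture is true.
\end{mainthm}

The inequality \eqref{eq:eggert} is a case of a result that does not involve the Frobenius map. For an ideal $I$, let $I^n$ be the span of all products of $n$ elements of $I$.

\begin{mainthm}\label{thm:B}
Let $n\ge2$, and let $k$ be an infinite field whose characteristic is zero or at least $n$. Every finite-dimensional commutative nilpotent $k$-algebra $R$ has an ideal $I$ such that
\[
\dim R/I+\dim I^n\ \le\ \frac1n\dim R .
\]
\end{mainthm}

For $n=p=\operatorname{char}k$ this implies \eqref{eq:eggert}, because $\dim R^{(p)}\le\dim R/I+\dim I^p$. The algebras $xk[x]/(x^{nd+1})$ show that both theorems are sharp.

Bergman \cite[\S4]{Be} asked whether the conclusion of the next corollary holds for all $n$ over every algebraically closed field. We answer this completely in characteristic zero. In positive characteristic we leave some exponents open, the first case being $p=2$, $n=3$.

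\begin{maincor}\label{cor:C}
Let $k$ be algebraically closed and let $n\ge1$. If $\operatorname{char}k=p>0$, assume that $n=mp^e$ with $1\le m<p$ and $e\ge0$. If $V\subseteq R$ is a subspace such that $v^n\ne0$ for all nonzero $v\in V$, then $\dim R\ge n\dim V$.
\end{maincor}

We turn to the problem that motivated Eggert. For a finite abelian $p$-group $G$, put $G^{p^j}=\{g^{p^j}:g\in G\}$ and $d_j(G)=\log_p|G^{p^j}|$. Call $G$ \emph{admissible} if
\[
d_j(G)\ \ge\ p\,d_{j+1}(G)\qquad\text{for all }j\ge0 .
\]
This condition is explicit: if $G=\prod_i(C_{p^i})^{m_i}$, then $d_j(G)=\sum_{i>j}(i-j)m_i$.

A \emph{left brace} is an abelian group $(B,+)$ with a product satisfying $a\cdot(b+c)=a\cdot b+a\cdot c$, such that $a\circ b=a+b+a\cdot b$ is a group operation. The group $(B,\circ)$ is its \emph{multiplicative group}.

\begin{mainthm}\label{thm:D}
For an abelian group $G$ of order $p^d$, the following are equivalent.
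\begin{enumerate}
\item[(a)] $G$ is admissible.
\item[(b)] $G$ is the adjoint group of a commutative nilpotent $\F_p$-algebra.
\item[(c)] $G$ is isomorphic to a subgroup of $\mathrm{AGL}_d(\F_p)$ that acts regularly on $\F_p^d$.
\item[(d)] $G$ is the multiplicative group of a left brace with elementary abelian additive group.
\end{enumerate}
Moreover, every left brace $B$ of $p$-power order with abelian multiplicative group satisfies the sharp inequality
\[
\operatorname{rank}(B,+)\ \le\ \frac{p}{p-1}\operatorname{rank}(B,\circ).
\]
\end{mainthm}

Fuchs' problem asks which abelian groups are unit groups of rings. For finite groups in positive characteristic, partial answers were given by Del Corso and Dvornicich \cite{DD} and by Chebolu and Lockridge \cite{CL}. We obtain the complete answer for finite abelian groups in prime characteristic.

\begin{maincor}\label{cor:E}
A finite abelian group is the unit group of a unital ring of characteristic $p$ if and only if it is a direct product of groups of the form $C_{p^f-1}\times P^f$. Here $f\ge1$, $P$ is an admissible $p$-group, and $P^f$ is the direct product of $f$ copies of $P$. In particular, a finite abelian $2$-group is the unit group of a ring of characteristic $2$ if and only if it is admissible.
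\end{maincor}

Finally, we obtain the conjecture stated by Bergman in \cite[\S3]{Be}.

\begin{maincor}\label{cor:F}
Let $\Sigma$ be a finite commutative nilpotent semigroup with zero. For every $n\ge1$, the number of nonzero $n$-th powers in $\Sigma$ is at most $(|\Sigma|-1)/n$.
\end{maincor}

Eggert \cite{Eg} already showed that his conjecture would determine the possible adjoint groups, and Bergman \cite{Be} showed that it would imply Corollary~\ref{cor:F}. The equivalence of (b), (c) and (d) is also known \cite{CDS,Ru}. We include these short deductions to keep the paper self-contained.

\subsection*{Method}
We take the Jordan decomposition of multiplication by a generic element $\ell$ on $R/S$. By differentiating with respect to the coefficients of $\ell$, we show that a block of size $\lambda$ contributes at most $\lfloor\lambda/p\rfloor$ to $\dim R^{(p)}$, with one exception. A block with $\lambda\equiv-1\pmod p$ may contribute one more vector. Such a block is exactly one dimension too small for \eqref{eq:eggert}. However, the extra vector lies in $S$, which supplies the missing dimension.

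Jordan types of generic elements are a standard tool in the study of Lefschetz properties \cite{HW}. Differentiating a relation satisfied at a generic point is a classical device, used for instance by Gordan and Noether for forms with vanishing Hessian \cite{GN}. No results from these sources are needed below.

\section{Differentiating a generic element}\label{sec:key}

Fix a basis $e_1,\dots,e_N$ of $R$, and let $A=k\cdot1\oplus R$ be the algebra obtained by adjoining an identity. Let $K$ be any field containing $k$, and let $L=K(t_1,\dots,t_N)$ be a rational function field. For a $k$-subspace $U\subseteq A$, write $U_L=L\otimes_kU$.

The space $S$ is the kernel of the linear map $x\mapsto(e_1x,\dots,e_Nx)$ on $R$. Kernels commute with extension of scalars, so
\begin{equation}\label{eq:soc}
S_L=\{x\in R_L: e_ix=0\text{ for all }i\}=\{x\in R_L:xR_L=0\}.
\end{equation}
The \emph{generic element} of $R$ is
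\[
\ell=t_1e_1+\dots+t_Ne_N\in R_L .
\]
Let $\partial_i=(\partial/\partial t_i)\otimes\mathrm{id}$ act on $A_L=L\otimes_kA$. This is a derivation of the ring $A_L$. It preserves every subspace of the form $U_L$. Thus
\begin{equation}\label{eq:der}
\partial_i(R_L)\subseteq R_L,\qquad \partial_i(S_L)\subseteq S_L,\qquad \partial_i\ell=e_i .
\end{equation}

\begin{keylemma}
Let $g\in A_L$ satisfy $\partial_ig=0$ for all $i$, and let $j\ge0$ be an integer with $j!\ne0$ in $k$. Put
\[
M=\{q\in R_L: g\ell^jq\in S_L\}.
\]
Then for $1\le m\le j+1$ and all $q_1,\dots,q_m\in M$,
\[
g\,\ell^{\,j+1-m}\,q_1\cdots q_m\in S_L .
\]
In particular, $gq^{j+1}\in S_L$ for every $q\in M$.
\end{keylemma}

\begin{proof}
We use induction on $m$. The case $m=1$ is the definition of $M$.

Suppose the claim holds for some $m\le j$, and put $h=j+1-m$. Then $1\le h\le j$, so $h\ne0$ in $k$. Let $q_1,\dots,q_{m+1}\in M$. By induction, $u=g\ell^hq_1\cdots q_m$ lies in $S_L$. By \eqref{eq:der}, so does $\partial_iu$, and hence $q_{m+1}\,\partial_iu=0$. By the Leibniz rule this equation reads
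\[
h\,e_i\,g\,\ell^{h-1}q_1\cdots q_{m+1}
+\sum_{\nu=1}^{m}(\partial_iq_\nu)
\Bigl(g\,\ell^h\prod_{\substack{1\le\mu\le m+1\\ \mu\ne\nu}}q_\mu\Bigr)=0 .
\]
Each product over $\mu$ has exactly $m$ factors, all from $M$. By induction, each expression in large parentheses therefore lies in $S_L$. Since $\partial_iq_\nu\in R_L$, every term of the sum over $\nu$ vanishes.

Dividing by $h$, we get $e_i\cdot g\ell^{h-1}q_1\cdots q_{m+1}=0$ for all $i$. By \eqref{eq:soc}, $g\ell^{h-1}q_1\cdots q_{m+1}\in S_L$, which is the claim for $m+1$.
\end{proof}

\section{Proof of Eggert's conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Use the notation of Section~\ref{sec:key} with $K=k$, and put $s=\dim S$.

In a commutative algebra of characteristic $p$ we have $(\sum c_iv_i)^p=\sum c_i^pv_i^p$. Hence the span of all $p$-th powers equals the span of the $p$-th powers of any basis. Applying this to $e_1,\dots,e_N$ gives
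\[
(R_L)^{(p)}=(R^{(p)})_L .
\]
So we may compute $\dim R^{(p)}$ from any $L$-basis of $R_L$.

Multiplication by $\ell$ is a nilpotent $L$-linear operator on $R_L/S_L$. Let its Jordan blocks have sizes $\lambda_1,\dots,\lambda_b$, and lift generators of these blocks to $q_1,\dots,q_b\in R_L$. Then $\ell^{\lambda_i}q_i\in S_L$, and the elements
\[
\ell^cq_i\qquad(1\le i\le b,\quad 0\le c<\lambda_i),
\]
together with a basis of $S_L$, form a basis of $R_L$. The $p$-th power of an element of $S_L$ is zero. Therefore $(R_L)^{(p)}$ is spanned by the elements
\begin{equation}\label{eq:span}
\ell^{pc}q_i^{\,p}\qquad(1\le i\le b,\quad c\ge0).
\end{equation}

Write $\lambda_i=pa_i+r_i$ with $0\le r_i\le p-1$. Since the characteristic is $p$, the element $g=\ell^{pa_i}$ is killed by $\partial_1,\dots,\partial_N$. Also $r_i!\ne0$ in $k$, and $g\ell^{r_i}q_i\in S_L$. The Key Lemma gives
\[
\ell^{pa_i}q_i^{\,r_i+1}\in S_L .
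\]
Put $w_i=\ell^{pa_i}q_i^{\,p}$. It follows that
\[
w_i\in S_L\ \text{ if } r_i=p-1,\qquad w_i=0\ \text{ if } r_i<p-1 .
\]
In both cases $\ell w_i=0$, so the elements \eqref{eq:span} with $c>a_i$ vanish.

Let $a=\sum_ia_i$, let $u$ be the number of indices with $r_i=p-1$, and let $w$ be the dimension of the $L$-span of $w_1,\dots,w_b$. The list \eqref{eq:span} has $a$ entries with $c<a_i$. At most $u$ of the $w_i$ are nonzero, and all of them lie in $S_L\cap(R^{(p)})_L=(S\cap R^{(p)})_L$. Thus
\[
\dim R^{(p)}\le a+w,\qquad w\le u,\qquad w\le\dim(S\cap R^{(p)}).
\]
Consequently
\begin{align*}
\dim R=s+\sum_i\lambda_i
&\ \ge\ s+pa+(p-1)u\\
&\ \ge\ p(a+w)+(s-w)\\
&\ \ge\ p\dim R^{(p)}+\dim S/(S\cap R^{(p)}).\qedhere
\end{align*}
\end{proof}

\begin{example}
Exceptional blocks do occur when equality holds. Let $R$ be the maximal ideal of $k[x,y]/(xy,\ y^p-x^{p+1})$. It has basis $x,\dots,x^{p+1},y,\dots,y^{p-1}$, so $\dim R=2p$, and $S=kx^{p+1}$. The Jordan blocks of $\ell$ on $R_L/S_L$ have sizes $p$ and $p-1$, with generators $x$ and $y$. The first block contributes $x^p$ to $R^{(p)}$. The second contributes the exceptional vector $y^p\in S$. So $\dim R^{(p)}=2$.
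\end{example}

\section{Arbitrary exponents}

For general $n$, the derivations need not kill $\ell^n$. We therefore use a new generic element after every $n$ steps.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N=\dim R$ and $s=\dim S$. We may assume $N\ge1$. The hypothesis on the characteristic says that $(n-1)!\ne0$ in $k$.

Let $L$ be the rational function field over $k$ in variables $t_{a,i}$, where $0\le a<N$ and $1\le i\le N$. In $A_L$ put
\[
\ell_a=\sum_i t_{a,i}e_i,\qquad f_0=1,\qquad f_{a+1}=f_a\ell_a .
\]
Since $R^{N+1}=0$, we have $f_NR_L=0$. We first construct the required ideal over $L$, and then specialize.

\smallskip
\emph{Step 1: a filtration.}
For $0\le a<N$ and $0\le j\le n$, define the ideal
\[
M_{a,j}=\{q\in R_L: f_a^{\,n}\ell_a^{\,j}q\in S_L\}.
\]
We have $M_{a,j}\subseteq M_{a,j+1}$ and $M_{a,n}=M_{a+1,0}$. So these ideals form a chain from $M_{0,0}=S_L$ to $M_{N-1,n}=R_L$. For $0\le j<n$ put
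\[
c_{a,j}=\dim_L M_{a,j+1}/M_{a,j},\qquad C_j=\sum_a c_{a,j}.
\]
Then $C_0+\dots+C_{n-1}=N-s$.

For $j\le n-2$, multiplication by $\ell_a$ embeds $M_{a,j+2}/M_{a,j+1}$ in $M_{a,j+1}/M_{a,j}$. Hence $C_0\ge C_1\ge\dots\ge C_{n-1}$, and so
\begin{equation}\label{eq:avg}
(n-1)\,C_{n-2}+(C_{n-1}+s)\ \le\ N .
\end{equation}
The kernel of multiplication by $\ell_a$ on $R_L/M_{a,j}$ is $M_{a,j+1}/M_{a,j}$. The cokernel has the same dimension, so
\begin{equation}\label{eq:coker}
c_{a,j}=\dim_L R_L/(M_{a,j}+\ell_aR_L).
\end{equation}

\smallskip
\emph{Step 2: the ideals and their codimensions.}
For $0\le j<n$ put
\[
I_j=\sum_{a=0}^{N-1}f_aM_{a,j}.
\]
This is an ideal of $R_L$. Multiplication by $f_a$ induces a surjection
\[
R_L/(M_{a,j}+\ell_aR_L)\longrightarrow (f_aR_L+I_j)/(f_{a+1}R_L+I_j).
\]
Summing dimensions over $a$ and using \eqref{eq:coker}, we obtain
\begin{equation}\label{eq:codim}
\dim_L R_L/I_j\le C_j .
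\end{equation}

\smallskip
\emph{Step 3: their $n$-th powers.}
We claim that
\begin{equation}\label{eq:powers}
(I_{n-1})^n\subseteq S_L,\qquad (I_{n-2})^n=0 .
\end{equation}
Let $j\in\{n-2,n-1\}$. The space $(I_j)^n$ is spanned by the products
\[
x=\prod_{\nu=1}^n f_{a_\nu}q_\nu,\qquad q_\nu\in M_{a_\nu,j}.
\]
Let $a=\min_\nu a_\nu$. Order the factors so that $a_1=\dots=a_m=a$ and $a_\nu>a$ for $\nu>m$. For $\nu>m$ the element $f_{a_\nu}$ is a multiple of $f_a\ell_a$. Hence $x$ is a multiple in $A_L$ of
\[
y=f_a^{\,n}\,\ell_a^{\,n-m}\,q_1\cdots q_n .
\]
The element $g=f_a^{\,n}$ does not involve $t_{a,1},\dots,t_{a,N}$. So the Key Lemma applies with $\ell=\ell_a$ and $M=M_{a,j}$, taking for $K$ the field generated over $k$ by the other variables.

If $j=n-1$, the lemma gives $f_a^{\,n}\ell_a^{\,n-m}q_1\cdots q_m\in S_L$. Thus $y\in S_L$, and so $x\in S_L$.

If $j=n-2$, put $m'=\min(m,n-1)$. The lemma gives
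\[
z=f_a^{\,n}\,\ell_a^{\,n-1-m'}q_1\cdots q_{m'}\in S_L .
\]
Since $n-1-m'\le n-m$ and $m'<n$, the element $y$ is a multiple of $zq_n=0$. Thus $x=0$, and \eqref{eq:powers} is proved.

Write $\varphi(I)=\dim_L R_L/I+\dim_L I^n$. By \eqref{eq:codim} and \eqref{eq:powers},
\[
\varphi(I_{n-2})\le C_{n-2},\qquad \varphi(I_{n-1})\le C_{n-1}+s .
\]
By \eqref{eq:avg}, at least one of these two ideals, say $J$, satisfies $\varphi(J)\le N/n$.

\smallskip
\emph{Step 4: specialization.}
Choose a basis $b_1,\dots,b_d$ of $J$ whose coordinates in $e_1,\dots,e_N$ are polynomials in the $t_{a,i}$. Since $k$ is infinite, we can give the variables values in $k$ at which a nonzero $d\times d$ minor of the coordinate matrix stays nonzero. The specialized vectors span a subspace $I\subseteq R$ of dimension $d$.

The rank of a polynomial matrix cannot increase under specialization. The vectors $b_\nu$ and $e_ib_\nu$ together have rank $d$ over $L$, so $I$ is an ideal. The products $b_{\nu_1}\cdots b_{\nu_n}$ have rank $\dim_LJ^n$, so $\dim_kI^n\le\dim_LJ^n$. Therefore
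\[
\dim R/I+\dim I^n\le\varphi(J)\le N/n. \qedhere
\]
\end{proof}

To check sharpness, take $R=xk[x]/(x^{nd+1})$. Every ideal has the form $I=(x^a)$ with $1\le a\le nd+1$, and
\[
\dim R/I+\dim I^n=a-1+\max(0,\,nd-na+1)\ \ge\ d=\frac1n\dim R .
\]

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The case $n=1$ is trivial. Suppose next that $n\ge2$ and that the characteristic is zero or at least $n$. Take $I$ as in Theorem~\ref{thm:B}. The map $v\mapsto v^n$ from $V\cap I$ to $I^n$ is given by $\dim I^n$ homogeneous polynomials of degree $n$ with no nontrivial common zero. Over an algebraically closed field, such a system has at least as many equations as unknowns. So $\dim(V\cap I)\le\dim I^n$, and
\[
\dim V\le\dim R/I+\dim I^n\le\frac1n\dim R .
\]

Now let $\operatorname{char}k=p$ and $n=mp^e$ with $1\le m<p$. Since $k$ is perfect, $R'=\{x^{p^e}:x\in R\}$ is a subalgebra and $V'=\{v^{p^e}:v\in V\}$ is a subspace of $R'$. The semilinear map $v\mapsto v^{p^e}$ is injective on $V$, so $\dim V'=\dim V$. Every nonzero element of $V'$ has nonzero $m$-th power, so $\dim R'\ge m\dim V$ by the cases already proved. Applying Theorem~\ref{thm:A} $e$ times gives $\dim R\ge p^e\dim R'\ge n\dim V$.
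\end{proof}

\section{Adjoint groups, braces, units and semigroups}

A finite abelian $p$-group $G$ has exactly $d_j(G)-d_{j+1}(G)$ cyclic factors of order greater than $p^j$. So the numbers $d_j(G)$ determine $G$, and $\operatorname{rank}G=d_0(G)-d_1(G)$.

Let $R$ be an algebra over $\F_{p^f}$, and put $R_j=\{x^{p^j}:x\in R\}$. This is a subalgebra, and $R_{j+1}=(R_j)^{(p)}$. The identity $(1+x)^{p^j}=1+x^{p^j}$ and Theorem~\ref{thm:A} give
\begin{equation}\label{eq:dj}
d_j(R^\circ)=f\dim R_j,\qquad \dim R_j\ge p\dim R_{j+1}.
\end{equation}

Conversely, let $\delta=(\delta_0,\delta_1,\dots)$ be a sequence of nonnegative integers with $\delta_j\ge p\delta_{j+1}$ for all $j$. Such a sequence is eventually zero. Put $T_i=x\F_{p^f}[x]/(x^{p^i+1})$. Then $\dim(T_i)_j$ equals $p^{i-j}$ for $j\le i$ and is $0$ for $j>i$. Let $T(\delta,f)$ be the direct product, over all $i\ge0$, of $\delta_i-p\delta_{i+1}$ copies of $T_i$. Then
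\begin{equation}\label{eq:realize}
\dim T(\delta,f)_j=\sum_{i\ge j}p^{i-j}(\delta_i-p\delta_{i+1})=\delta_j .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The equivalence of (a) and (b) follows from \eqref{eq:dj} and \eqref{eq:realize} with $f=1$.

(b)$\Rightarrow$(c). The maps $b\mapsto a+(1+a)b$, for $a\in R$, form a regular group of affine transformations of $R$ isomorphic to $R^\circ$.

(c)$\Rightarrow$(d). For $a\in\F_p^d$, let $\tau_a$ be the unique element of the subgroup with $\tau_a(0)=a$. Put $a\circ b=\tau_a(b)$. Then $\tau_{a\circ b}=\tau_a\tau_b$, so $(\F_p^d,\circ)$ is a group isomorphic to $G$. The product $a\cdot b=\tau_a(b)-a-b$ is additive in $b$, so it defines a left brace.

(d)$\Rightarrow$(b). Let $B$ be any finite left brace with $(B,\circ)$ abelian. Its product $a\cdot b=a\circ b-a-b$ is commutative, and hence distributive on both sides. Expanding $(a\circ b)\circ c=a\circ(b\circ c)$ now gives $(a\cdot b)\cdot c=a\cdot(b\cdot c)$. So $B$ is a finite commutative Jacobson radical ring, and is therefore nilpotent. If $(B,+)$ is elementary abelian, then $B$ is an $\F_p$-algebra.

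For the last assertion, we have just seen that $B$ is a commutative nilpotent ring. So $R=B/pB$ is a commutative nilpotent $\F_p$-algebra of dimension $\operatorname{rank}(B,+)$, and $R^\circ$ is a quotient of $(B,\circ)$. Thus
\[
\operatorname{rank}(B,\circ)\ \ge\ \operatorname{rank}R^\circ=\dim R-\dim R^{(p)}\ \ge\ \frac{p-1}{p}\dim R .
\]
Equality holds for $B=x\F_p[x]/(x^{pm+1})$, for every $m\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Suppose that a unital ring of characteristic $p$ has finite abelian unit group $G$. The $\F_p$-span of $G$ is a finite commutative subring whose unit group is again $G$. This subring is a product of finite local rings of characteristic $p$. Each of these contains a copy of its residue field, and so has the form $\F_{p^f}\oplus R$ with $R$ a nilpotent $\F_{p^f}$-algebra. Its unit group is $C_{p^f-1}\times R^\circ$.

Put $\delta_j=\dim R_j$. By \eqref{eq:dj} and \eqref{eq:realize}, the group $P=T(\delta,1)^\circ$ is defined and admissible, and $d_j(P^f)=f\delta_j=d_j(R^\circ)$ for all $j$. Hence $R^\circ\cong P^f$.

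Conversely, let $P$ be admissible and put $\delta_j=d_j(P)$. Then the ring $\F_{p^f}\oplus T(\delta,f)$ has unit group $C_{p^f-1}\times P^f$. Direct products of such rings realize direct products of such groups.

If $p=2$ and $G$ is a $2$-group, every factor has $f=1$. The last statement follows because a direct product of admissible groups is admissible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
We follow \cite[\S3]{Be}. The set $\Sigma^{(n)}$ of $n$-th powers is again a finite commutative nilpotent semigroup with zero, and $(\Sigma^{(m)})^{(n)}=\Sigma^{(mn)}$. So it suffices to treat a prime $n=p$.

Let $R$ be the $\F_p$-algebra with basis $\Sigma\setminus\{0\}$ and the multiplication of $\Sigma$, where the zero of $\Sigma$ is identified with $0\in R$. Then $R^{(p)}$ has basis $\Sigma^{(p)}\setminus\{0\}$, and Theorem~\ref{thm:A} gives the result.
\end{proof}

\end{document}
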